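\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Bin}{Bin}

\title{Critical avalanches in the random-field Ising model on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the zero-temperature random-field Ising model, driven by a slowly increasing field, on a random $d$-regular graph with $n$ vertices. For every $d\ge4$ and every smooth, symmetric, strictly unimodal disorder we locate the critical point, proving a conjecture of Dhar, Shukla and Sethna. At that point we show that the number of avalanches of size at least $s$ is asymptotic to a constant times
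\[ n\,s^{-5/4}\qquad\text{for }1\ll s\ll n^{4/5}.\]
This establishes the integrated avalanche exponent $9/4$ predicted by the mean-field theory of crackling noise, and we also obtain the near-critical scaling function. The largest avalanches have order $n^{4/5}$ and converge, after rescaling, to the excursion lengths of a two-sided Brownian motion with cubic drift. An avalanche $A$ times larger than this scale appears with probability $\exp(-(I_*+o(1))A^5)$, for an explicit universal constant $I_*$.
\end{abstract}

\section{Introduction}

The driven random-field Ising model was introduced by Sethna et al.~\cite{Sethna93} to describe hysteresis and Barkhausen noise in magnets, and it has become a standard model of crackling noise \cite{SDM}. Each vertex $v$ of a $d$-regular graph carries a spin, initially down, and a random field $RZ_v$. The $Z_v$ are independent copies of a random variable $Z$, and $R>0$ is called the \emph{disorder}. An external field $h$ rises from $-\infty$ to $\infty$. A down spin with $k$ up neighbours flips, permanently, as soon as
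\begin{equation}\label{rule}
h+RZ_v+2k-d\ge0 .
\end{equation}
One flip may cause others. The set of spins that flip at the same value of $h$ is an \emph{avalanche}; by monotonicity it does not depend on the order in which the flips are made.

We take the graph to be uniform among simple $d$-regular graphs on $n$ vertices, with $d\ge4$ fixed and $dn$ even. We assume that $Z$ has a smooth even density which is strictly decreasing on $[0,\infty)$, the usual choice being Gaussian. Let $S_1\ge S_2\ge\cdots$ be the avalanche sizes. Write $N(s)$ for the number of avalanches of size $s$, and $N_\ge(s)$ for the number of size at least $s$. The physics literature \cite{Sethna93,DS,PDS} predicts a critical disorder $R_c$ such that
\begin{enumerate}[(i)]
\item if $R>R_c$, then all avalanches are small;
\item if $R<R_c$, then one avalanche contains a positive fraction of the spins;
\item as $R\downarrow R_c$, the frequency of avalanches of size $s$ is $s^{-9/4}$ times a function of $(R-R_c)\sqrt s$, for models in the mean-field class.
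\end{enumerate}

Dhar, Shukla and Sethna \cite{DSS} solved the model on the $d$-regular tree in terms of a fixed point equation, and compared the solution with simulations on random regular graphs. For Gaussian fields and $d=4,5$ they found that the critical point lies at $h=1$, at the disorder for which the symmetric fixed point becomes degenerate. They conjectured that the same holds for every $d\ge4$. If $\Sigma_j$ denotes a sum of $j$ independent fair signs, independent of $Z$, then their condition reads
\begin{equation}\label{Rc}
(d-1)\,\P\big(|\Sigma_{d-2}+R_cZ|\le1\big)=1 .
\end{equation}
We prove this conjecture in Lemma \ref{cusp}. On the finite graph it has the following consequence.

\begin{thm}\label{threshold}
Equation \eqref{Rc} has a unique solution $R_c>0$. For fixed $R$ there are constants $c,C\in(0,\infty)$ such that, with high probability, $S_1\le C\log n$ if $R>R_c$, and $S_1\ge cn$ if $R<R_c$.
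\end{thm}

Our main concern is (iii). That prediction comes from calculations in which $n$ is sent to infinity first, so it does not say how large an avalanche can be in a finite system. We give a description of the critical point that
\begin{itemize}
\item proves the exponent $9/4$ and its scaling function, for a single sample of the graph and the fields;
\item identifies the finite-size cutoff, the critical window and the scaling limit;
\item covers all sizes $1\ll s\ll n$.
\end{itemize}
To state it, define
\[
D(\rho)=\frac1{\sqrt{2\pi}}\int_\R(\rho+u^2)\,e^{-(\rho+u^2)^2/2}\dd u,
\qquad
I_*=\frac1{10\,(1+2\cdot7^{-1/4})^4}.
\]
Let $B$ be a two-sided standard Brownian motion and, for $\lambda\in\R$, let
\[w(u)=B(u)-\lambda u-u^3/3,\qquad u\in\R .\]
Denote by $e_1\ge e_2\ge\cdots$ the lengths of the components of $\{u:w(u)>\inf_{v\le u}w(v)\}$. Our proof will show that they can be ordered in this way.

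\begin{thm}\label{main}
There are constants $\kappa,\gamma>0$, depending on $d$ and the law of $Z$, with the following properties. Let $R=R_c+\gamma\lambda n^{-2/5}$, where $\lambda=\lambda(n)$ is bounded below. Let $s=s(n)\to\infty$ be integers, and write $s=\kappa An^{4/5}$.
\begin{enumerate}[(a)]
\item If $s=o(n^{4/9})$ and $\lambda\sqrt A\to\rho\in[0,\infty)$, then
\[\frac{N(s)}{n\,s^{-9/4}}\to\kappa^{5/4}D(\rho)\quad\text{in probability}.\]
\item If $s=o(n^{4/5})$ and $\lambda\sqrt A\to\rho\in[0,\infty)$, then
\[\frac{N_\ge(s)}{n\,s^{-5/4}}\to\kappa^{5/4}\int_1^\infty v^{-9/4}D(\rho\sqrt v)\dd v\quad\text{in probability}.\]
\item If $\lambda$ is constant, then for every $k$,
\[\frac{(S_1,\dots,S_k)}{\kappa n^{4/5}}\to(e_1,\dots,e_k)\quad\text{in distribution},\]
and the fields at which these avalanches occur tend to $1$ in probability.
\item If $\lambda$ is bounded, $A\to\infty$ and $s=o(n)$, then
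\[\P(S_1\ge s)=\exp\big(-(I_*+o(1))A^5\big).\]
\end{enumerate}
\end{thm}

The constants $\kappa$ and $\gamma$ are given in \eqref{constants}, and they are the only way in which the degree and the law of the disorder enter. The quantity $\lambda\sqrt A$ is a constant multiple of $(R-R_c)\sqrt s$, so part (a) is the scaling form in (iii). It holds in the whole range where $ns^{-9/4}\to\infty$. In part (d) we find the leading order of the exponent and do not attempt to find a prefactor.

The proof reveals the graph while the field is being raised, so that avalanches become excursions of a single walk above its past minimum. At $R_c$ the drift of this walk is negative except at one time, where it has a double zero. This is the source of the cubic in $w$. It is important that we index avalanches by the number of edges revealed rather than by $h$. The largest avalanches are then found in a deterministic time window, and the number of avalanches in a time interval is governed by how far the walk falls.

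\vspace{3mm}\noindent
\textbf{Structure of the paper}. Section \ref{ballotsec} records the ballot-type estimate needed for part (a). In Section \ref{explsec} we locate the critical point, set up the exploration and prove Theorem \ref{threshold}. Parts (a) and (b) of Theorem \ref{main} are proved in Section \ref{countsec}, and parts (c) and (d) in Section \ref{largesec}.

\vspace{3mm}\noindent
\textbf{Notation}. We write $\Phi$ for the distribution function of $Z$, and $p_{m,k}(x)=\binom mkx^k(1-x)^{m-k}$. We set $r=R-R_c$ and $r_-=\max(-r,0)$. The letters $c$ and $C$ denote constants in $(0,\infty)$ that do not depend on $n$ and may differ between occurrences. ``With high probability'' (whp) means with probability tending to one, and $O_\P$, $o_\P$ have their usual meanings. We omit the rounding of large times to integers.

\subsection{Related work}

Dahmen and Sethna \cite{DS} computed the mean-field avalanche distribution at a given field, using a Poisson approximation and a cyclic symmetry. The distribution integrated over the field was studied by Perkovi\'c, Dahmen and Sethna \cite{PDS}. On the regular tree, Sabhapandit, Shukla and Dhar \cite{SSD} found an exact equation for the generating function of avalanche sizes. They derived the integrated exponent $5/2$ below $R_c$, and examined the fixed point equation numerically for $d=4,5,6$. Handford, P\'erez-Reche and Taraskin \cite{HPT} studied avalanches on regular graphs through a branching process, and a branching process also appears in our proof of part (a).

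At a fixed field the model is bootstrap percolation with random thresholds. On random graphs with given degrees, laws of large numbers for such processes were proved by Balogh and Pittel \cite{BP} and Lelarge \cite{Lelarge}, among others, and a central limit theorem by Amini, Bayraktar and Chakraborty \cite{ABC}. In view of these works, the main new content of Theorem \ref{threshold} is the analysis of the fixed point equation. Rodionov \cite{Rodionov} has recently obtained Gaussian and parabolic Brownian windows for the ignition of a cascade when the degrees grow, as well as the leading-order threshold in a cubic regime. These papers concern the cascade caused by one seed set, whereas we count the jumps along the whole sweep. For non-rigorous finite-size scaling at a tricritical point of a related epidemic, see \cite{CBHJ}. We know of no earlier proof of any part of Theorem \ref{main}.

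Parts (c) and (d) are analogues of two results on the critical Erd\H{o}s--R\'enyi graph. Aldous \cite{Aldous} showed that its component sizes, divided by $n^{2/3}$, converge to the excursion lengths of a Brownian motion with parabolic drift. Pittel \cite{Pittel} found the upper tail of the largest component, whose leading exponent is $A^3/8$. We use Aldous's method of encoding by excursions, with a half-edge exploration as in Nachmias and Peres \cite{NP}. The random labels in the proof of Lemma \ref{fluid} are a device of Janson and Luczak \cite{JL}. In Lemma \ref{oneblock} we compare the exploration with an i.i.d.\ walk and then apply a ballot-type formula, a technique used for near-critical Erd\H{o}s--R\'enyi graphs by De Ambroggio and Roberts \cite{DR}.

\section{A ballot-type estimate}\label{ballotsec}

Let $Q_i$ be the total progeny of a Galton--Watson process with $i$ ancestors. Let $(X_m)$ be the random walk from $0$ whose steps are distributed as the offspring number minus one. The hitting time form of the ballot theorem \cite{Dwass} states that
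\begin{equation}\label{dwass}
\P(Q_i=m)=\frac im\,\P(X_m=-i).
\end{equation}

\begin{lem}\label{ballot}
Let the offspring law range over a compact set of laws on $\{0,\dots,d-1\}$, each charging every point. Write $1+\mu$ for its mean and $\varsigma^2$ for its variance. Then, uniformly over these laws and over $1\le i\le d$, as $m\to\infty$,
\[
\P(Q_i=m)=\frac{i}{\sqrt{2\pi\varsigma^2m^3}}\Big(e^{-\mu^2m/(2\varsigma^2)}+o(1)\Big)
\qquad\text{and}\qquad
\P(Q_i=m)\le Cm^{-3/2}e^{-c\mu^2m}.
\]
\end{lem}

\begin{proof}
The steps are bounded, and their characteristic functions are at most $e^{-cy^2}$ in modulus for $y\in[-\pi,\pi]$, with a common $c$. The local central limit theorem therefore holds uniformly, and the first claim follows from \eqref{dwass}.

For the second, split $X_m$ into two independent halves. If $X_m=-i$, then one half is at distance at least $|\mu m+i|/2$ from its mean. By Hoeffding's inequality this has probability at most $Ce^{-c\mu^2m}$. Given that half, the other takes the required value with probability at most $Cm^{-1/2}$.
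\end{proof}

\section{The exploration process and the proof of Theorem \ref{threshold}}\label{explsec}

Let $q_k(h)=\Phi((d-2k-h)/R)$ be the probability that \eqref{rule} fails. The fixed point equation of \cite{DSS} is $F(x,h)=x$, where
\[F(x,h)=\sum_{k=0}^{d-1}p_{d-1,k}(x)\big(1-q_k(h)\big).\]
The partial derivatives $F_x$ and $F_h$ are positive, and $F(x,\cdot)$ increases from $0$ to $1$. Hence for each $x\in(0,1)$ there is a unique $\eta(x)$ with $F(x,\eta(x))=x$. It is smooth in $(x,R)$, tends to $-\infty$ as $x\to0$ and tends to $\infty$ as $x\to1$. Set
\begin{equation}\label{mudef}
\mu(x)=F_x(x,\eta(x))-1,\qquad\text{so that}\qquad\eta'(x)=-\frac{\mu(x)}{F_h(x,\eta(x))}.
\end{equation}
Since $F(1-x,2-h)=1-F(x,h)$, we have $\eta(1-x)=2-\eta(x)$ and $\mu(1-x)=\mu(x)$. In particular $\eta(1/2)=1$. The next lemma contains the conjecture of \cite{DSS}, and is proved in Section \ref{cuspsec}.

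\begin{lem}\label{cusp}
Equation \eqref{Rc} has a unique solution. If $R<R_c$ then $\mu(1/2)>0$. If $R\ge R_c$ then $\mu(x)<0$ for all $x\in(0,1)$, except when $R=R_c$ and $x=1/2$. Moreover there are $a,b>0$ such that, near this exceptional point,
\begin{equation}\label{expand}
\mu(x)=-ar-b(x-\tfrac12)^2+O\big(r^2+(x-\tfrac12)^4\big).
\end{equation}
\end{lem}

It follows that, on any compact subinterval of $(0,1)$ and for $|r|$ small enough,
\begin{equation}\label{mubound}
\mu(x)\le Cr_--c(x-\tfrac12)^2 .
\end{equation}

We work with the configuration model, in which each vertex has $d$ half-edges and these are paired uniformly at random. Neighbours are counted with multiplicity in \eqref{rule}. Conditioned on being simple, the resulting multigraph is the uniform $d$-regular graph. From now on $\P$ refers to the configuration model.

We reveal the pairing and run the dynamics together. A half-edge is \emph{free} if it has not been paired, and \emph{active} if it is free and its vertex is up. A down vertex has \emph{type} $k$ if $k$ of its half-edges have been paired, and it flips as soon as \eqref{rule} holds with this $k$. We begin with $h=-\infty$. Step $t=1,\dots,dn/2$ has two stages.
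\begin{itemize}
\item If no half-edge is active, raise $h$ until one is. Let $J_t\in\{0,\dots,d\}$ be the number of half-edges activated in this stage, $h_t$ the current field, $n_k(t)$ the number of down vertices of type $k$, and $\G_t$ the $\sigma$-field generated by everything seen so far.
\item Among the vertices with an active half-edge, take the one that flipped first. Pair its first active half-edge with a uniformly chosen other free half-edge. Let $\chi_t$ be the indicator that this causes a flip, and $\xi_t$ the resulting change in the number of active half-edges.
\end{itemize}
Let $Y_t$ be the number of active half-edges after step $t$, and let $W_t=\sum_{i\le t}\xi_i$. Then
\begin{equation}\label{YW}
Y_t=W_t+\sum_{i\le t}J_i .
\end{equation}
If $\tau<\tau'$ are consecutive zeros of $Y$, we call $(\tau,\tau']$ a \emph{block}. It \emph{starts} at $\tau$, and has \emph{length} $\tau'-\tau$ and \emph{size} $1+\sum_{\tau<t\le\tau'}\chi_t$. Each block is an avalanche of that size, and every avalanche of size at least $2$ is a block. A block of size $s$ has length between $s-1$ and $ds$. Since $Y\ge0$, \eqref{YW} gives
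\begin{align}
W_\tau&\le W_t&&\text{whenever }Y_\tau=0\text{ and }t\le\tau,\label{ladder}\\
W_t-W_\tau&=Y_t-J_{\tau+1}\ge-d&&\text{for }t\text{ in a block }(\tau,\tau'].\label{inblock}
\end{align}

Avalanches at extreme fields are easy to control. An avalanche at field $h$ is connected, and each of its vertices satisfies $|h+RZ_v|\le d$. Fix $H>d$ with $\P(R|Z|\ge H-d)\le1/(e^2d)$. There are at most $n(ed)^s$ connected sets of $s$ vertices, so
\begin{equation}\label{extreme}
\E\,\#\{\text{avalanches of size at least }s\text{ with }|h|>H\}\le ne^{-s}.
\end{equation}
Next fix $\delta\in(0,1/4)$ with $\eta(\delta)<-H-1$ and $\eta(1-\delta)>H+1$. As $R$ always stays in a compact subset of $(0,\infty)$, we may take $H$ and $\delta$ independent of $n$. Put
\[x_t=1-\sqrt{1-2t/(dn)},\]
and let $[t_0,t_1]$ be the set of times with $x_t\in[\delta,1-\delta]$.

\begin{lem}\label{fluid}
Let $n^{-1/2}\le\eps\le1$. With probability at least $1-Ce^{-cn\eps^2}$, for all $t\le t_1$ and $0\le k\le d$,
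\begin{align}
n_k(t)&=n\,p_{d,k}(x_t)\,q_k(h_t)+O(\eps n),\label{nk}\\
Y_{t-1}&=dn(1-x_t)\big(F(x_t,h_t)-x_t\big)+O(\eps n).\label{Yfluid}
\end{align}
\end{lem}

To describe the steps of the walk, evaluate the $q_k$ at $h=\eta(x)$ and define
\[\pi_k(x)=\frac{p_{d-1,k}(x)\,(q_k-q_{k+1})}{1-x}\quad(0\le k\le d-1),\qquad\theta(x)=\sum_k\pi_k(x).\]
We have $\pi_k(x)>0$ and $\theta(x)<(1-F(x,\eta(x)))/(1-x)=1$. Let $\nu_x$ be the law of a pair $(\xi,\chi)$ that equals $(d-2-k,1)$ with probability $\pi_k(x)$, and $(-1,0)$ with probability $1-\theta(x)$. Under $\nu_x$,
\begin{equation}\label{mean}
\E[\xi+1]=\sum_k(d-1-k)\pi_k(x)=(d-1)\sum_kp_{d-2,k}(x)(q_k-q_{k+1})=1+\mu(x).
\end{equation}

\begin{prop}\label{steps}
Suppose that $R>R_c$ is fixed, or that $r\to0$ and $r_-=O(n^{-2/5})$. Let $n^{-9/20}\le\eps=o(1)$. With probability at least $1-Ce^{-cn\eps^2}$, for all $t\in[t_0,t_1]$ we have $|h_t-\eta(x_t)|\le\eps$, $Y_t\le\eps n$ and
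\begin{equation}\label{TV}
\big\|\P\big((\xi_t,\chi_t)\in\cdot\mid\G_t\big)-\nu_{x_t}\big\|_{\mathrm{TV}}\le\eps .
\end{equation}
\end{prop}

We call the event in Proposition \ref{steps} the \emph{good event}. On it $h_{t_0}<-H$ and $h_{t_1}>H$, so every avalanche with $|h|\le H$ takes place within $[t_0,t_1]$.

It is convenient to make \eqref{TV} hold surely, and we adopt the following convention whenever we use the proposition. From the first $t\ge t_0$ at which \eqref{TV} fails, or from time $t_1+1$ if that is earlier, we draw the $(\xi_t,\chi_t)$ independently from $\nu_{x_t}$, with $x_t$ frozen at $1-\delta$ after $t_1$. Any later block is started with $J_t=1$. On the good event this changes nothing up to time $t_1$.

Our last lemma lets us return to simple graphs. Call a step \emph{defective} if it creates a loop or repeats an edge.

\begin{lem}\label{simple}
Uniformly in $t\le t_1$, step $t$ of the exploration is defective with conditional probability $O(1/n)$. Given the first $t$ steps, if none is defective then the multigraph is simple with probability $e^{-\Lambda_t-\Lambda_t^2}+o(1)$. Here $\Lambda_t=\sum_vd_v(d_v-1)/(2\sum_vd_v)\le d$, where $d_v$ is the number of free half-edges at $v$.
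\end{lem}

Taking $t=0$ shows that the multigraph is simple with probability bounded away from $0$. Thus convergence in probability, and upper bounds on probabilities up to a constant factor, transfer to the simple graph. Lemmas \ref{fluid} and \ref{simple} and Proposition \ref{steps} are proved in Section \ref{fluidsec}.

\begin{proof}[Proof of Theorem \ref{threshold}]
Take $\eps=n^{-1/3}$. If $R>R_c$, then Lemma \ref{cusp}, \eqref{mean} and \eqref{TV} give $\E[\xi_t\mid\G_t]\le-c$ for $t\ge t_0$. By \eqref{inblock} and Azuma's inequality, the probability that a block of length at least $m$ starts in $[t_0,t_1]$ is at most $Cne^{-cm}$. Together with \eqref{extreme}, this proves the first claim.

If $R<R_c$, then $\eta$ is strictly decreasing on some interval $[x',x'']\subset(\delta,1-\delta)$ with $x'<1/2<x''$. Since $Y\ge0$ and the field never decreases, \eqref{Yfluid} shows that whp $h_t\ge\eta(x')-o(1)$ once $x_t\ge x'$. If $Y_{t-1}=0$ for some $t$ with $x_t\in[1/2,x'']$, then \eqref{Yfluid} gives $h_t\le\eta(1/2)+o(1)$, a contradiction. Hence whp some block has length at least $cn$, and so size at least $cn/d$.
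\end{proof}

\subsection{Locating the critical point: proof of Lemma \ref{cusp}}\label{cuspsec}

Let $f_j(y)=\P(|y+\Sigma_j+RZ|\le1)$. This is twice the density at $y$ of $\Sigma_j+U+RZ$, where $U$ is an independent uniform variable on $[-1,1]$. The law of $\Sigma_j+U$ is a finite mixture of uniform laws on intervals $[-\alpha,\alpha]$. So $f_j$ is a positive combination of the functions $\Phi((y+\alpha)/R)-\Phi((y-\alpha)/R)$. It follows that $f_j$ is even and strictly decreasing in $|y|$, and that $\partial_Rf_j(0)<0$.

We can write $F(x,h)=\E\,\Phi((h-1+\Sigma)/R)$, where $\Sigma$ is a sum of $d-1$ independent signs, each positive with probability $x$. Differentiating in $x$ replaces one sign by a central difference. Thus
\begin{align}
F_x(\tfrac12,h)&=(d-1)f_{d-2}(h-1),\nonumber\\
F_{xx}(\tfrac12,h)&=(d-1)(d-2)\big(f_{d-3}(h)-f_{d-3}(h-2)\big),\label{Fxx}\\
F_{xxx}(\tfrac12,1)&=-2(d-1)(d-2)(d-3)\big(f_{d-4}(0)-f_{d-4}(2)\big)<0.\label{Fxxx}
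\end{align}
In particular $\mu(1/2)=(d-1)f_{d-2}(0)-1$ has negative derivative in $R$, and it tends to $-1$ as $R\to\infty$. As $R\to0$ it tends to $(d-1)\max_kp_{d-2,k}(1/2)-1$. This is positive, because for $d\ge4$ these $d-1$ binomial probabilities are not all equal. So $R_c$ exists and is unique, and $\mu(1/2)$ has the sign of $R_c-R$.

Now consider the set of $R\ge R_c$ for which $\mu(x)\ge0$ for some $x$. It contains $R_c$, and it is bounded because $F_x\le C/R$. It is closed because $\mu(x)\to-1$ as $x\to0$ or $x\to1$, locally uniformly in $R$. Take $R$ to be its largest element. By continuity in $R$ we then have $\mu\le0$ everywhere. Let $x$ be any zero of $\mu$ and put $h=\eta(x)$. As $x$ is a maximum, $\mu'(x)=0$, and $\eta'(x)=0$ by \eqref{mudef}. Therefore
\[F(x,h)=x,\qquad F_x(x,h)=1,\qquad F_{xx}(x,h)=0 .\]

We claim that $x=1/2$. If not, we may assume by symmetry that $x>1/2$. With $z_k=h-1+2k-(d-3)$ we have
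\[F_{xx}(y,h)=(d-1)(d-2)\sum_{k=0}^{d-3}p_{d-3,k}(y)\big(f_0(z_k+1)-f_0(z_k-1)\big),\]
and the last bracket has the sign of $-z_k$. So the coefficients change sign at most once, from positive to negative. By Descartes' rule of signs in the variable $y/(1-y)$, the point $x$ is the only zero of $F_{xx}(\cdot,h)$ in $(0,1)$, and $F_{xx}(y,h)>0$ for $0<y<x$. This has two consequences. First, $F_{xx}(1/2,h)>0$, which by \eqref{Fxx} forces $h<1$. Second, $F_x(y,h)<1$ for $y<x$, so
\[F(\tfrac12,h)=x-\int_{1/2}^xF_x(y,h)\dd y>\tfrac12=F(\tfrac12,1),\]
which forces $h>1$. This contradiction proves the claim. Hence $\mu(1/2)=0$, so the largest element is $R_c$ itself, and $1/2$ is then the only zero of $\mu$.

Finally, at $R=R_c$ we have $\eta'(1/2)=0$ by \eqref{mudef} and $\eta''(1/2)=0$ by symmetry, so $\mu''(1/2)=F_{xxx}(1/2,1)$. Since $\mu$ is even about $1/2$ for every $R$, Taylor's theorem gives \eqref{expand} with
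\[a=-(d-1)\,\partial_Rf_{d-2}(0),\qquad b=-\tfrac12F_{xxx}(\tfrac12,1),\]
both evaluated at $R_c$. We have seen that $a>0$, and $b>0$ by \eqref{Fxxx}.\qed

\subsection{Proofs of Lemmas \ref{fluid} and \ref{simple} and Proposition \ref{steps}}\label{fluidsec}

\begin{proof}[Proof of Lemma \ref{fluid}]
Give the half-edges independent labels, uniform on $[0,1]$. At each step pair the selected active half-edge with the other free half-edge of smallest label, and call this label $U_t$, with $U_0=0$. After step $t$ the free labels are conditionally independent and uniform on $[U_t,1]$, so this rule does produce uniform partners. It also follows that
\[-\log(1-U_t)=\sum_{i\le t}\frac{E_i}{dn-2i+1}\]
for independent standard exponentials $E_i$. For $t\le t_1$ the mean of this sum is $-\log(1-x_t)+O(1/n)$. By the maximal form of Bernstein's inequality,
\[\P\Big(\max_{t\le t_1}|U_{t-1}-x_t|>\eps\Big)\le Ce^{-cn\eps^2}.\]

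Let $K_v(x)$ be the number of labels at $v$ that are at most $x$. While $v$ is down, its paired half-edges are exactly those with labels up to the current value of $U$. Once $v$ has flipped, \eqref{rule} remains true with $k=K_v(U)$, since $U$ and $h$ only increase. Hence
\[n_k(t)=\#\{v:K_v(U_{t-1})=k,\ RZ_v<d-2k-h_t\}.\]
Kiefer's inequality \cite{Kiefer} states that the empirical distribution function of $n$ i.i.d.\ points of $\R^2$ is uniformly within $\eps$ of its mean, except with probability $Ce^{-cn\eps^2}$. We apply it to the pairs formed by $Z_v$ and the $j$th smallest label at $v$, for each $j$. It shows that $\#\{v:K_v(x)=k,\ RZ_v<d-2k-h\}$ equals $np_{d,k}(x)q_k(h)+O(\eps n)$ simultaneously for all $x$, $h$ and $k$. This proves \eqref{nk}.

Counting free half-edges gives
\[Y_{t-1}+J_t=dn-2(t-1)-\sum_k(d-k)n_k(t).\]
Since $dn-2t=dn(1-x_t)^2$ and $\sum_k(d-k)p_{d,k}(x)q_k(h)=d(1-x)(1-F(x,h))$, we obtain \eqref{Yfluid}.
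\end{proof}

\begin{proof}[Proof of Proposition \ref{steps}]
It is enough to prove the three bounds with $O(\eps)$ in place of $\eps$, on the event of Lemma \ref{fluid}. Fix $\delta'\in(0,\delta)$ with $2\delta'\le F(0,\eta(\delta))$. By \eqref{mudef} and \eqref{mubound}, or by Lemma \ref{cusp} when $R>R_c$ is fixed,
\begin{equation}\label{nearmono}
\eta(x)\le\eta(x')+Cr_-^{3/2}\le\eta(x')+\eps\qquad\text{for }\delta'\le x\le x'\le1-\delta .
\end{equation}

Let $t\in[t_0,t_1]$. Since $Y_{t-1}\ge0$, \eqref{Yfluid} gives $h_t\ge\eta(x_t)-C\eps$. For the reverse bound let $t'$ be the first step of the block containing $t$. Then $h_{t'}=h_t$ and $Y_{t'-1}=0$, so $F(x_{t'},h_t)\le x_{t'}+C\eps$. If $x_{t'}\ge\delta'$, this gives $h_t\le\eta(x_{t'})+C\eps$. If $x_{t'}<\delta'$, it gives $F(0,h_t)<2\delta'$ and hence $h_t<\eta(\delta)$. In both cases \eqref{nearmono} yields $h_t\le\eta(x_t)+C\eps$. Substituting into \eqref{Yfluid}, we get $Y_t=O(\eps n)$.

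Given $\G_t$, all that is known about the field of a down vertex of type $k$ is that \eqref{rule} fails. If this vertex supplies the partner, it flips with probability $1-q_{k+1}(h_t)/q_k(h_t)$, and then $d-k-1$ half-edges become active. So $(\xi_t,\chi_t)=(d-2-k,1)$ with conditional probability
\[\frac{(d-k)\,n_k(t)}{dn-2t+1}\Big(1-\frac{q_{k+1}(h_t)}{q_k(h_t)}\Big)=\pi_k(x_t)+O(\eps).\]
The partner is itself active with probability $O(\eps)$, and the outcome is then $(-2,0)$. In all other cases it is $(-1,0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{simple}]
Active half-edges are selected one vertex at a time. So every revealed edge whose endpoints both still have free half-edges meets the vertex currently being used, and there are at most $d$ such edges. At least $cn$ half-edges are free. The first claim follows, and so does the fact that the rest of the pairing repeats a revealed edge with probability $O(1/n)$. The rest of the pairing is a configuration model with bounded degrees $(d_v)$. By \cite{Bollobas}, it is simple with probability $e^{-\Lambda_t-\Lambda_t^2}+o(1)$.
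\end{proof}

\section{Proof of parts (a) and (b) of Theorem \ref{main}}\label{countsec}

We first introduce the scales used in all four parts. Let $\theta$ be the mean of $\chi$ and $\sigma^2>0$ the variance of $\xi$, under $\nu_{1/2}$ at $R=R_c$. Define
\begin{equation}\label{constants}
\beta=\frac{4b}{d^2},\qquad T=\Big(\frac\sigma\beta\Big)^{2/5}n^{4/5},\qquad
\kappa=\theta\Big(\frac\sigma\beta\Big)^{2/5},\qquad\gamma=\frac{\sigma^{4/5}\beta^{1/5}}a .
\end{equation}
Put $\ell=s/\theta=AT$, which is the typical length of a block of size $s$. We use Proposition \ref{steps} with $\eps=n^{-9/20}$ in parts (a)--(c), and with $\eps=(s/n)^{9/4}$ in part (d).

For $t\ge t_0$ let $\bar\xi_t=\E[\xi_t\mid\G_t]=\mu(x_t)+O(\eps)$, and let $M$ be the martingale with increments $\xi_t-\bar\xi_t$. At the time $t_c=3dn/8$ we have $x_t=1/2$ and $\mathrm dx_t/\mathrm dt=2/(dn)$. Our constants satisfy $ar=\lambda\sigma/\sqrt T$ and $\beta T^2/n^2=\sigma/\sqrt T$. So by \eqref{expand} and \eqref{TV}, when $t-t_c=o(n)$,
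\begin{equation}\label{drift}
\begin{gathered}
\bar\xi_t=-\frac{\sigma}{\sqrt T}\Big((1+o(1))\lambda+(1+o(1))\frac{(t-t_c)^2}{T^2}\Big)+O(\eps),\\
\operatorname{Var}(\xi_t\mid\G_t)=\sigma^2+o(1),\qquad\E[\chi_t\mid\G_t]=\theta+o(1).
\end{gathered}
\end{equation}
All these error terms are bounded deterministically. Our first two lemmas say that long blocks occur only near $t_c$.

\begin{lem}\label{far}
There is a constant $C_0$ with the following property. If $m\ge1$ is an integer and $z\ge\max\{4m,\,C_0(T+n\sqrt\eps)\}$, then the expected number of blocks of length at least $m$ that start in $[t_0,t_1]$, at distance at least $z$ from $t_c$, is at most
\[C\big(1+nm^{-5/4}\big)\exp(-cmz^4/n^4).\]
\end{lem}

\begin{lem}\label{lastzero}
Let $\eps=n^{-9/20}$ and $T\le z=o(n)$. Then the last zero of $Y$ before $t_c-z$ is $t_c-O_\P(z)$, and $\max_{|t-t_c|\le z}Y_t=O_\P(\sqrt z)$.
\end{lem}

To pass from lengths to sizes, fix $\zeta\in(0,1)$. Call a time $\tau$ \emph{typical} if
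\[\Big|\sum_{\tau<t\le\tau+m}\chi_t-\theta m\Big|\le\zeta s/2\qquad\text{for }m=(1-\zeta)\ell\text{ and }m=(1+\zeta)\ell .\]
For a block that starts at a typical time, and $s$ large,
\begin{equation}\label{convert}
\text{length}\ge(1+\zeta)\ell\quad\Longrightarrow\quad\text{size}\ge s\quad\Longrightarrow\quad\text{length}\ge(1-\zeta)\ell .
\end{equation}
By \eqref{drift} and Azuma's inequality, if $z$ and $s$ are $o(n)$ then
\begin{equation}\label{atypical}
\E\,\#\{\tau:|\tau-t_c|\le z,\ \tau\text{ is not typical}\}\le Cne^{-c\zeta^2s}.
\end{equation}

In parts (a) and (b) we have $A\to0$, and avalanches of size about $s$ are spread over a time of order
\[L=TA^{-1/4}\asymp n\ell^{-1/4}.\]
Note that $T\ll L\ll n$ and $L/\ell=A^{-5/4}=\kappa^{5/4}ns^{-5/4}\to\infty$. Write $t=t_c+uL$ and $g(u)=\rho+u^2$. For bounded $u$, \eqref{drift} becomes
\begin{equation}\label{driftL}
\bar\xi_t=-\frac\sigma{\sqrt\ell}\big(g(u)+o(1)\big),
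\end{equation}
and the same formula holds for $\mu(x_t)$. The next two lemmas concern a single block whose first step is $t=t_c+uL$. Their error terms are uniform in $u$ and in the past.

\begin{lem}\label{oneblock}
Under the hypotheses of part (a), for fixed $K$ and $|u|\le K$,
\[\P(\text{size}=s\mid\G_t)=\frac{J_t}{s\sigma\sqrt{2\pi\ell}}\Big(e^{-g(u)^2/2}+o(1)\Big).\]
For all $t\in[t_0,t_1]$ this probability is at most $Cs^{-3/2}e^{-cu^4}$.
\end{lem}

\begin{lem}\label{longblock}
Under the hypotheses of part (b), for fixed $K,y>0$ and $1/K\le|u|\le K$,
\[\P(\text{length}\ge y\ell\mid\G_t)=\frac{J_t}{\sigma\sqrt\ell}\big(\Psi_y(g(u))+o(1)\big),
\qquad\text{where }\Psi_y(g)=\int_y^\infty\frac{e^{-g^2v/2}}{\sqrt{2\pi v^3}}\dd v .\]
\end{lem}

We prove these four lemmas in Sections \ref{farsec} and \ref{blocksec}. Both estimates for a single block are linear in $J_t$, so we need only the sum of the $J_t$ and not their law. By \eqref{YW}, this sum over an interval is the increment of $Y$ minus the increment of $W$. Within distance $O(L)$ of $t_c$, both $Y$ and the oscillation of $M$ are $O_\P(\sqrt L)$, by Lemma \ref{lastzero} and Doob's inequality. As $\sqrt L=o(L/\sqrt\ell)$, \eqref{driftL} gives, for fixed $u_1<u_2$,
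\begin{equation}\label{Jsum}
\sum_{u_1L<t-t_c\le u_2L}J_t=\frac{\sigma L}{\sqrt\ell}\Big(\int_{u_1}^{u_2}g(u)\dd u+o_\P(1)\Big).
\end{equation}

We also use the following observation. Consider the number of blocks with a given property, and its \emph{compensator}: the sum, over blocks, of the probability of the property given $\G_t$ at the first step $t$. The difference between the two is a martingale indexed by the blocks. If we stop it when the compensator exceeds $x$, its variance is at most $x+1$. So if $a_n\to\infty$ and the compensator divided by $a_n$ converges in probability to a constant, then the count divided by $a_n$ has the same limit.

\begin{proof}[Proof of part (a)]
By \eqref{extreme} and Proposition \ref{steps}, it suffices to count the blocks of size $s$ that start in $[t_0,t_1]$. By Lemma \ref{oneblock} and \eqref{Jsum}, the blocks with $|u|\le K$ contribute
\[\frac L{s\ell}\Big(\frac1{\sqrt{2\pi}}\int_{-K}^Kg(u)e^{-g(u)^2/2}\dd u+o_\P(1)\Big)\]
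to the compensator.

For the other blocks, note that $|\bar\xi_t|\le C(1+u^2)/\sqrt\ell$ throughout $[t_0,t_1]$. Whp $Y$ and the oscillation of $M$ are at most $\eps n=n^{11/20}$ on this interval, while $L/\sqrt\ell\ge cn^{2/3}$. So whp, for all $i\ge0$ at once, the $J_t$ with $|u|\le2^i$ sum to at most $C8^iL/\sqrt\ell$. By the bound in Lemma \ref{oneblock}, the blocks with $|u|>K$ then contribute at most
\[\frac{CL}{s\ell}\sum_{i:\,2^i>K}8^ie^{-c16^i}.\]
Letting $K\to\infty$, we find that the compensator is $(D(\rho)+o_\P(1))L/(s\ell)$. Since $L/(s\ell)=\kappa^{5/4}ns^{-9/4}\to\infty$, the result follows.
\end{proof}

\begin{proof}[Proof of part (b)]
Again we need only count blocks that start in $[t_0,t_1]$. Those of size at least $s$ have length at least $s-1$. So at most $CL/(K\ell)+1$ of them have $|u|<1/K$. By Lemma \ref{far}, the expected number with $|u|>K$ is at most $C(L/\ell)e^{-cK^4}$.

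By Lemma \ref{longblock}, \eqref{Jsum} and the observation on compensators, the number of blocks with $1/K\le|u|\le K$ and length at least $y\ell$ is
\[\frac L\ell\Big(\int_{1/K\le|u|\le K}g(u)\Psi_y(g(u))\dd u+o_\P(1)\Big).\]
Apply this with $y=1\pm\zeta$ and use \eqref{convert}. The number of atypical starts is $o_\P(ns^{-5/4})$ by \eqref{atypical}. Letting $\zeta\to0$ and $K\to\infty$ shows that $N_\ge(s)/(L/\ell)$ converges in probability to
\[\int_1^\infty\!\!\int_\R\frac{\rho+u^2}{\sqrt{2\pi v^3}}\,e^{-(\rho+u^2)^2v/2}\dd u\dd v=\int_1^\infty v^{-9/4}D(\rho\sqrt v)\dd v,\]
where we substituted $u\mapsto v^{-1/4}u$.
\end{proof}

\subsection{Proofs of Lemmas \ref{far} and \ref{lastzero}: blocks far from the critical time}\label{farsec}

\begin{proof}[Proof of Lemma \ref{far}]
On each side of $t_c$, divide the possible starting times into intervals of $m$ consecutive integers, the $j$th at distance at least $z+jm$ from $t_c$, for $j\ge0$. At most one block of length at least $m$ starts in each. During the $j$th interval and the following $m$ steps, the distance from $t_c$ is at least $(z+jm)/2$. If $C_0$ is large, \eqref{mubound} shows that $\bar\xi_t\le-g_j$ there, with $g_j=c(z+jm)^2/n^2$.

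If a block of length at least $m$ starts at a time $\tau$ in this interval, then \eqref{inblock} gives $M_{\tau+m}-M_\tau\ge g_jm-d$. By the maximal form of Azuma's inequality over these $2m$ steps, this has probability at most $Ce^{-cg_j^2m}$. Since $(z+jm)^4\ge z^4+j^4m^4$, the expected number of blocks is at most
\[Ce^{-cmz^4/n^4}\sum_{j\ge0}e^{-cj^4m^5/n^4}\le C\big(1+nm^{-5/4}\big)e^{-cmz^4/n^4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lastzero}]
On the good event, step $t_c-z$ has field $1+o(1)$, so its block starts in $[t_0,t_1]$. If the start is at distance between $2^iz$ and $2^{i+1}z$ from $t_c$, with $i$ large, then the block has length at least $2^{i-2}z$. Since $z\ge T$, Lemma \ref{far} bounds the probability of this by $C\exp(-c32^i)$. Summing over $i$ proves the first claim.

By \eqref{inblock}, it follows that $\max_{|t-t_c|\le z}Y_t$ is at most $d$ plus the largest rise of $W$ within distance $O_\P(z)$ of $t_c$. The martingale contributes $O_\P(\sqrt z)$ to this rise. By \eqref{mubound}, the drift is at most $Cn^{-2/5}$ and is positive for only $O(T)$ steps, so it contributes $O(\sqrt T)$.
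\end{proof}

\subsection{Proofs of Lemmas \ref{oneblock} and \ref{longblock}: a single block}\label{blocksec}

\begin{proof}[Proof of Lemma \ref{oneblock}]
Write $j=J_t$ and $x=x_t$. Let $P$ be the probability that a block started with $j$ active half-edges has size $s$ when its steps are i.i.d.\ with law $\nu_x$. We first show that
\begin{equation}\label{ratio}
\P(\text{size}=s\mid\G_t)=(1+o(1))P .
\end{equation}
A block of size $s$ has at most $ds$ steps. During these steps the conditional law of each outcome is within $\eps'=\eps+Cs/n$ of $\nu_x$, and $s\eps'\to0$ because $4/9<9/20$. The atoms of $\nu_x$ are bounded below. So a sequence of outcomes that avoids $(-2,0)$ has $(1+O(\eps'))^{ds}=1+o(1)$ times its i.i.d.\ probability. This gives the lower bound in \eqref{ratio}.

In a general sequence, replace each $(-2,0)$ by two copies of $(-1,0)$. The result is again a block of size $s$. Each replacement accounts for a factor of at most $C\eps'$ in the probability, and the original sequence is determined by the result and the positions of the replacements. Summing over these positions costs a factor of at most $(1+C\eps')^{ds}=1+o(1)$. This proves \eqref{ratio}.

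With i.i.d.\ steps, each active half-edge independently causes a flip with probability $\theta(x)$. The flips after the initial one therefore form a Galton--Watson process with $\Bin(j,\theta(x))$ ancestors. Its offspring law is $\Bin(d-1-k,\theta(x))$, where $k$ is chosen with probability $\pi_k(x)/\theta(x)$. This law has mean $1+\mu(x)$ by \eqref{mean}. At the critical point its variance is
\[\theta\sum_k\pi_k(\tfrac12)(d-1-k)(d-2-k)=\theta\sigma^2 .\]
Now $P$ is the probability that the total progeny is $s-1$. For $|u|\le K$, Lemma \ref{ballot} gives
\[P=\frac{j\theta}{\sqrt{2\pi\theta\sigma^2s^3}}\Big(e^{-\mu(x)^2s/(2\theta\sigma^2)}+o(1)\Big),\]
which is the first claim, by \eqref{driftL} and $s=\theta\ell$. The second follows from the upper bound in Lemma \ref{ballot}, since \eqref{mubound} implies $\mu(x)^2s\ge cu^4-C$.
\end{proof}

For larger $s$ the step law changes too much during a block for this comparison to work. We use an approximate martingale instead.

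\begin{proof}[Proof of Lemma \ref{longblock}]
By passing to subsequences we may assume that $J_t=j$ and $g(u)\to g>0$. We condition on $\G_t$ throughout. Choose $m$ with $\ell\ll m\ll L$, and let $\mathcal T$ be the minimum of $m$ and the length of the block. Let $Y^{(i)}$ be the number of active half-edges after $i$ steps of the block, with $Y^{(0)}=j$. Up to time $\mathcal T$ the drift is $-(g+o(1))\sigma/\sqrt\ell$. As $Y^{(\mathcal T)}\ge0$, optional stopping gives $\E\mathcal T\le C\sqrt\ell$. In particular $\P(\mathcal T=m)=o(\ell^{-1/2})$.

Fix $\omega>0$, let $\alpha=\sqrt{g^2+2\omega}-g$, and set
\[V_i=\exp\Big(-\frac{\alpha Y^{(i)}}{\sigma\sqrt\ell}-\frac{\omega i}\ell\Big)\le1 .\]
On $\{i<\mathcal T\}$, the conditional mean of $V_{i+1}/V_i$ is
\[1+\frac{\alpha g+\alpha^2/2-\omega+o(1)}{\ell}=1+o(1/\ell).\]
Hence $\E V_{\mathcal T}=V_0+o(1/\ell)\,\E\mathcal T=V_0+o(\ell^{-1/2})$. Also $V_{\mathcal T}=e^{-\omega\mathcal T/\ell}$ unless $\mathcal T=m$. Writing $G_n(y)=(\sigma\sqrt\ell/j)\,\P(\mathcal T\ge y\ell)$, we deduce that
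\[\omega\int_0^\infty e^{-\omega y}G_n(y)\dd y=\frac{\sigma\sqrt\ell}j\,\E\big[1-e^{-\omega\mathcal T/\ell}\big]\to\alpha .\]
On the other hand,
\[\alpha=\int_0^\infty(1-e^{-\omega v})\frac{e^{-g^2v/2}}{\sqrt{2\pi v^3}}\dd v=\omega\int_0^\infty e^{-\omega y}\Psi_y(g)\dd y .\]
By the continuity theorem for Laplace transforms, $G_n(y)\dd y$ converges vaguely to $\Psi_y(g)\dd y$. Each $G_n$ is monotone and the limit is continuous, so $G_n(y)\to\Psi_y(g)$ for every $y>0$.
\end{proof}

\section{Proof of parts (c) and (d) of Theorem \ref{main}}\label{largesec}

In this section $W$ is interpolated linearly between integer times.

\begin{proof}[Proof of part (c)]
Let
\[w_n(u)=\frac{W_{t_c+uT}-W_{t_c}}{\sigma\sqrt T},\qquad\cZ_n=\Big\{\frac{t-t_c}T:Y_t=0\Big\}.\]
By \eqref{drift} and the martingale functional central limit theorem, applied from time $t_c-KT$ for each $K$, we have $w_n\to w$ in distribution, uniformly on compact sets. Let $\cZ=\{u:w(u)=\inf_{v\le u}w(v)\}$. This set is unbounded in both directions, since $w(u)\to\mp\infty$ as $u\to\pm\infty$.

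Almost surely, the running infimum of $w$ is not constant on any neighbourhood of a point of $\cZ$. Indeed, otherwise there would be rationals $q<q'$ with $\inf_{(-\infty,q]}w=\min_{[q,q']}w$. This has probability zero, because $\min_{[q,q']}w-w(q)$ has no atoms and is independent of the increments before $q$.

We claim that $\cZ_n\to\cZ$ in distribution in the Fell topology on closed sets. That topology is compact. So along a subsequence, using Skorokhod's representation, we may assume that $(w_n,\cZ_n)\to(w,\cZ')$ almost surely. By \eqref{ladder}, $\cZ'\subset\cZ$. By Lemma \ref{lastzero}, $\cZ'$ is unbounded below. If $u\notin\cZ'$, let $z$ be the last point of $\cZ'$ before $u$. Passing to the limit in \eqref{inblock} shows that $w\ge w(z)$ on $[z,u']$ for some $u'>u$. The running infimum is then constant near $u$, so $u\notin\cZ$. Thus $\cZ'=\cZ$, which proves the claim.

It follows that the gaps of $\cZ_n$ converge to those of $\cZ$ in any bounded region. By Lemma \ref{far}, for $\zeta\in(0,1)$ and large $K$, the expected number of blocks of length at least $\zeta T$ that start in $[t_0,t_1]$, at distance at least $KT$ from $t_c$, is at most $C\zeta^{-5/4}e^{-c\zeta K^4}$. By Fatou's lemma the same bound holds for the gaps of $\cZ$ that are longer than $\zeta$ and start outside $[-K,K]$. So $\cZ$ has finitely many gaps longer than $\zeta$. Letting $K\to\infty$ and then $\zeta\to0$, we see that the $k$ largest block lengths, divided by $T$, converge to $(e_1,\dots,e_k)$.

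By \eqref{drift} and Doob's inequality, each block within distance $O(T)$ of $t_c$ has size $\theta$ times its length, up to a uniform error $o_\P(T)$. A block shorter than $\zeta T$ has size at most $\zeta T+1$, and avalanches with $|h|>H$ have size $O(\log n)$ whp by \eqref{extreme}. Since $\theta T=\kappa n^{4/5}$, this proves the convergence in the configuration model. The fields are $\eta(1/2)+o(1)=1+o(1)$ whp, by Proposition \ref{steps}.

It remains to condition on simplicity. Let $t_\pm=t_c\pm n^{9/10}$, and let $E_\pm$ be the event that no step up to $t_\pm$ is defective. Then $\P(E_-)\ge c$, and $\P(E_-\setminus E_+)\to0$ by Lemma \ref{simple}. The argument above also applies under $\P(\,\cdot\mid E_-)$: the step laws after $t_-$ are unchanged, and all our upper bounds grow by at most a constant factor. Whp the $k$ largest avalanches are the $k$ largest blocks in $(t_-,t_+]$, and the latter are determined by the first $t_+$ steps. Finally, $\Lambda_{t_+}$ converges in probability to a constant, by \eqref{nk} and Proposition \ref{steps}. So by Lemma \ref{simple}, conditioning on simplicity and conditioning on $E_-$ give laws for the first $t_+$ steps that are $o(1)$ apart in total variation.
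\end{proof}

For part (d) we need the cheapest way for the walk to make a long excursion. For an absolutely continuous function $f$, write
\[\mathcal I(f)=\frac12\int\big(f'(u)+u^2\big)^2\dd u,\]
the integral being over the domain of $f$. The following lemma is proved in Section \ref{varsec}.

\begin{lem}\label{variational}
Let $y>0$, and let $\psi=\psi_{\alpha,y}$ be the derivative of the least concave majorant of $u^3/3$ on $[\alpha,\alpha+y]$. If $f\ge f(\alpha)$ on this interval, then $\mathcal I(f)\ge\frac12\int\psi^2$. Moreover
\[\min_{\alpha\in\R}\ \frac12\int_\alpha^{\alpha+y}\psi_{\alpha,y}^2=I_*y^5,\]
and the minimum is attained at some $\alpha\in[-y,0]$.
\end{lem}

\begin{proof}[Proof of part (d)]
Recall that now $\eps=(s/n)^{9/4}$, and that $A^5\asymp s^5/n^4$. Since $n^{4/5}\ll s\ll n$, we have $n\eps^2\gg A^5$ and $s\gg A^5+\log n$. So the failure probability in Proposition \ref{steps}, and the right-hand sides of \eqref{extreme} and \eqref{atypical}, are eventually smaller than $e^{-CA^5}$ for every $C$. We may therefore ignore the corresponding events.

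Fix a large $K$, and for $u\in[-K,K+2]$ define
\[f_n(u)=\frac{W_{t_c+u\ell}-W_{t_c-K\ell}}{A^3\sigma\sqrt T}.\]
We have $\eps\ll(s/n)^2\asymp A^2/\sqrt T\to0$ and $\lambda=o(A^2)$. So by \eqref{drift}, the drift at time $t_c+u\ell$ is $-\sigma A^2(u^2+o(1))/\sqrt T$. Let $\varphi$ be a step function and put $\vartheta=A^2\varphi(u)/(\sigma\sqrt T)$. At that time,
\[\log\E\big[e^{\vartheta\xi_t}\mid\G_t\big]=\frac{A^4}T\Big(\frac{\varphi(u)^2}2-\varphi(u)u^2+o(1)\Big),\]
with a deterministic bound on the error. There are $AT$ steps per unit of $u$, so
\[A^{-5}\log\E\exp\Big(A^5\int\varphi\dd f_n\Big)\to\int\Big(\frac{\varphi(u)^2}2-\varphi(u)u^2\Big)\dd u .\]
The G\"artner--Ellis theorem now gives a large deviation principle for the finite-dimensional marginals of $f_n$. By Azuma's inequality, for fixed $x>0$ and small $\Delta$, the probability that $f_n$ oscillates by more than $x$ on some interval of length $\Delta$ is at most $(C/\Delta)\exp(-cx^2A^5/\Delta)$. Thus $(f_n)$ is exponentially tight. As in the proof of Mogulskii's theorem \cite[Section 5.1]{DZ}, it follows that $f_n$ satisfies a large deviation principle in $C[-K,K+2]$ with speed $A^5$ and good rate function $\mathcal I$. Here $\mathcal I(f)=\infty$ unless $f$ is absolutely continuous and $f(-K)=0$.

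\emph{Upper bound.} By Lemma \ref{far}, the probability that a block of size at least $s$ starts in $[t_0,t_1]$, at distance at least $K\ell$ from $t_c$, is at most $C\exp(-cK^4A^5)$. We choose $K$ with $cK^4>I_*$. If such a block starts closer to $t_c$, at a typical time, then it has length at least $(1-\zeta)\ell$. By \eqref{inblock}, for any fixed $x>0$ and large $n$, the function $f_n$ then lies in the closed set
\[\big\{f:\text{for some }\alpha\in[-K,K],\ f\ge f(\alpha)-x\text{ on }[\alpha,\alpha+1-\zeta]\big\}.\]
As $x\downarrow0$ these sets decrease to the one with $x=0$. Since $\mathcal I$ is good, its infima over them converge to its infimum over that set, which is at least $I_*(1-\zeta)^5$ by Lemma \ref{variational}. Letting $\zeta\to0$ gives the upper bound, and it transfers to the simple graph.

\emph{Lower bound.} Let $y=1+3\zeta$, and take the optimal $\alpha$ and $\psi$ from Lemma \ref{variational}. Consider the open set
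\[\mathcal O=\{f:f>f(\alpha)\text{ on }[\alpha+\zeta,\alpha+y]\}.\]
It contains the function with $f(-K)=0$ and $f'(u)=(\psi(u)+\zeta)\mathbf 1_{[\alpha,\alpha+y]}(u)-u^2$, because this function satisfies $f(u)-f(\alpha)\ge\zeta(u-\alpha)$ on $[\alpha,\alpha+y]$. Its rate is $I_*+O(\zeta)$. If $f_n\in\mathcal O$, then by \eqref{ladder} the process $Y$ has no zero in a fixed interval of $(1+2\zeta)\ell$ steps. If the first time of this interval is typical, these steps contain at least $s$ flips, all in one avalanche. Let $E$ be the event that some avalanche has at least $s$ flips by step $t_1$. We have shown that
\begin{equation}\label{lower}
\P(E)\ge\exp\big(-(I_*+o(1))A^5\big).
\end{equation}

To pass to the simple graph, let $\Q$ be the law of the exploration in which each partner up to step $t_1$ is uniform among the non-defective choices. By Lemma \ref{simple}, each step law changes by $O(1/n)$. So the density of $\Q$ with respect to $\P$, on histories of $t_1$ steps without defects, lies between $1$ and a constant. Hence Proposition \ref{steps} holds under $\Q$ with $2\eps$ in \eqref{TV}, and the proof of \eqref{lower} applies to $\Q$. Using Lemma \ref{simple} once more,
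\[\P(E\mid\text{simple})\ge c\,\P(E,\text{ no defective step up to }t_1)\ge c\,\Q(E),\]
which completes the proof.
\end{proof}

\subsection{The cheapest long excursion: proof of Lemma \ref{variational}}\label{varsec}

The function $\psi$ is non-negative and non-increasing. If $f\ge f(\alpha)$ on $[\alpha,\alpha+y]$, then integration by parts gives $\int\psi f'\ge0$. Also $\int\psi(u)u^2\dd u=\int\psi^2$, because $\psi(u)=u^2$ outside the interval where the majorant lies above the cubic, and on that interval $\psi$ equals the average of $u^2$. Hence
\[\int\psi(u)\big(f'(u)+u^2\big)\dd u\ge\int\psi^2,\]
and the Cauchy--Schwarz inequality proves the first claim.

For the second claim we may take $y=1$, by scaling. If $\alpha\le-1$, then $\psi(u)=u^2$, and $\int\psi^2$ is smallest at $\alpha=-1$. If $\alpha\ge-1/3$, then the majorant is the chord, with slope $\alpha^2+\alpha+1/3$, and this is smallest at $\alpha=-1/3$. So we may write the interval as $[-p,q]$, where $p+q=1$ and $1/3\le p\le1$. The majorant then follows the cubic on $[-p,-q/2]$, and continues along the tangent of slope $q^2/4$, which meets the cubic again at $q$. Therefore
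\[\frac12\int\psi^2=\frac12\Big(\frac{p^5-(q/2)^5}5+\frac{q^4}{16}\cdot\frac{3q}2\Big)=\frac1{10}\Big(p^5+\frac7{16}q^5\Big).\]
Subject to $p+q=1$, this is smallest at $p=(1+2\cdot7^{-1/4})^{-1}$, which lies in $[1/3,1]$. The minimum is $p^4/10=I_*$.\qed

\begin{thebibliography}{99}\small

\bibitem{Aldous} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.} 25 (1997), 812--854.

\bibitem{ABC} H.~Amini, E.~Bayraktar and S.~Chakraborty. A central limit theorem for diffusion in sparse random graphs. arXiv:2103.00357.

\bibitem{BP} J.~Balogh and B.~Pittel. Bootstrap percolation on the random regular graph. \emph{Random Structures Algorithms} 30 (2007), 257--286.

\bibitem{Bollobas} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1 (1980), 311--316.

\bibitem{CBHJ} K.~Chung, Y.~Baek, M.~Ha and H.~Jeong. Universality classes of generalized epidemic process on random networks. arXiv:1512.04457.

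\bibitem{DS} K.~Dahmen and J.~P. Sethna. Hysteresis, avalanches, and disorder-induced critical scaling: a renormalization-group approach. \emph{Phys. Rev. B} 53 (1996), 14872.

\bibitem{DR} U.~De Ambroggio and M.~I. Roberts. Unusually large components in near-critical Erd\H{o}s--R\'enyi graphs via ballot theorems. \emph{Combin. Probab. Comput.} 31 (2022).

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.

\bibitem{DSS} D.~Dhar, P.~Shukla and J.~P. Sethna. Zero-temperature hysteresis in the random-field Ising model on a Bethe lattice. \emph{J. Phys. A} 30 (1997), 5259. arXiv:cond-mat/9611028.

\bibitem{Dwass} M.~Dwass. The total progeny in a branching process and a related random walk. \emph{J. Appl. Probab.} 6 (1969), 682--686.

\bibitem{HPT} T.~P. Handford, F.~J. P\'erez-Reche and S.~N. Taraskin. Mechanisms of evolution of avalanches in regular graphs. arXiv:1302.7027.

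\bibitem{JL} S.~Janson and M.~J. Luczak. A simple solution to the $k$-core problem. \emph{Random Structures Algorithms} 30 (2007), 50--62.

\bibitem{Kiefer} J.~Kiefer. On large deviations of the empiric d.f.\ of vector chance variables and a law of the iterated logarithm. \emph{Pacific J. Math.} 11 (1961), 649--660.

\bibitem{Lelarge} M.~Lelarge. Diffusion and cascading behavior in random networks. \emph{Games Econom. Behav.} 75 (2012), 752--775.

\bibitem{NP} A.~Nachmias and Y.~Peres. Critical percolation on random regular graphs. \emph{Random Structures Algorithms} 36 (2010), 111--148.

\bibitem{PDS} O.~Perkovi\'c, K.~A. Dahmen and J.~P. Sethna. Disorder-induced critical phenomena in hysteresis: a numerical scaling analysis. arXiv:cond-mat/9609072.

\bibitem{Pittel} B.~Pittel. On the largest component of the random graph at a nearcritical stage. \emph{J. Combin. Theory Ser. B} 82 (2001), 237--269.

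\bibitem{Rodionov} A.~Rodionov. Seed barriers and ignition windows for bootstrap percolation with heterogeneous thresholds. arXiv:2612.00492.

\bibitem{SSD} S.~Sabhapandit, P.~Shukla and D.~Dhar. Distribution of avalanche sizes in the hysteretic response of the random-field Ising model on a Bethe lattice at zero temperature. \emph{J. Stat. Phys.} 98 (2000), 103--129.

\bibitem{Sethna93} J.~P. Sethna, K.~Dahmen, S.~Kartha, J.~A. Krumhansl, B.~W. Roberts and J.~D. Shore. Hysteresis and hierarchies: dynamics of disorder-driven first-order phase transformations. \emph{Phys. Rev. Lett.} 70 (1993), 3347.

\bibitem{SDM} J.~P. Sethna, K.~A. Dahmen and C.~R. Myers. Crackling noise. \emph{Nature} 410 (2001), 242--250.

\end{thebibliography}
\end{document}
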